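# Every acknowledgement-based protocol is transient

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1985 Kelly asked whether some acknowledgement-based protocol for the multiple-access channel is stable at some positive arrival rate. We prove that none is. For every such protocol and every positive rate, the backlog tends to infinity almost surely. This was previously known for rates of at least 0.531. We also prove that every backoff protocol has throughput zero. This strengthens the recent theorem of Goldberg and Lapinskas that no backoff protocol is positive recurrent.

## 1. Introduction

### The model

Time is divided into slots $0,1,2,\dots$. In each slot an independent Poisson number of messages is born, with mean $\nu>0$. If exactly one message is sent in a slot, it succeeds and leaves. If two or more are sent, they collide and all remain.

In an *acknowledgement-based protocol*, a message has no global clock and learns only whether its own sends succeed. Until it leaves, all its sends have failed. Its behaviour is therefore described by the random set $S\subseteq\mathbb Z_{\ge0}$ of ages at which it will send if it is still present.

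A protocol is thus an arbitrary law for $S$. A message born in slot $b$ draws an independent copy of $S$ and follows the *schedule* $b+S$ until it succeeds. The system starts empty. The *backlog* $Q(T)$ is the number of messages present at the end of slot $T$. The protocol is *stable* if the empty state is positive recurrent.

There are two standard subclasses. In a *backoff protocol*, a message that has had $i$ collisions sends in each slot with probability $q_i\in(0,1]$. In an *age-based protocol*, the events $\{s\in S\}$ are independent.

### Previous results

Kelly [10] asked whether any acknowledgement-based protocol is stable for any $\nu>0$, and ruled this out for $\nu>0.567$. Kelly and MacPhee [11] determined when only finitely many messages succeed. Aldous [1] proved that binary exponential backoff has throughput zero for every $\nu>0$. He conjectured that every backoff protocol is unstable.

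Goldberg, Jerrum, Kannan and Paterson [4] proved that every acknowledgement-based protocol is transient for $\nu\ge0.531$. To our knowledge this is still the best result for the whole class. For backoff protocols they proved transience for $\nu\ge0.42$. They also showed that the capacity of a backoff protocol, the supremum of the rates at which its throughput equals $\nu$, is at most $0.42$.

Goldberg and Lapinskas proved Aldous's conjecture outside an exceptional family [5], and in 2026 proved it in full [6]: no backoff protocol is positive recurrent. They leave open whether all backoff protocols are transient, whether all age-based protocols are unstable, and Kelly's question.

### New results

**Theorem 1.** *For every acknowledgement-based protocol and every $\nu>0$, almost surely*
$$
\lim_{T\to\infty}\frac{Q(T)}{\log T}=\infty
\qquad\text{and}\qquad
\limsup_{T\to\infty}\frac{\log Q(T)}{\log T}=1 .
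$$
*In particular, the system is empty only finitely often, so it is transient.*

This settles all three questions. For backoff protocols we also determine the capacity: it is zero.

**Theorem 2.** *For every backoff protocol and every $\nu>0$, almost surely only $o(T)$ messages succeed in the first $T$ slots. Equivalently, $Q(T)/T\to\nu$.*

We do not prove zero throughput for general acknowledgement-based protocols. That remains open when $S$ is almost surely infinite.

### The method

We start from the lower-bound method of Chrobak, Costello, Gąsieniec and Kowalski [2] for information gathering in radio networks. They treat a protocol without feedback as an arbitrary distribution on sets of transmission times. Their key lemma [2, §8] says that dependence among a station's transmissions cannot make a run of collisions appreciably less likely than in the independent case. Lemma 3 below is a Poisson form of this principle. We also follow [2, §6] in studying collisions through translates of transmission sets and a Hall-type inequality.

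The main new step is a dichotomy. Consider the first $K$ or so sends of a message.

- If their sumset with some small set fails to expand, then they can be covered efficiently by long intervals. Long intervals are cheap to jam, so all these sends fail with probability $e^{-o(K)}$.
- If all such sumsets expand, then a jam is very hard to end. It breaks down at rate $e^{-\gamma K}$, with $\gamma$ as large as we like.

In both cases, the breakdown rate of a jam is at most a high power of our lower bound on a message's survival probability. So either enough messages survive to make the backlog large, or a jam starts and persists.

## 2. Preliminaries

Intervals consist of integers, and logarithms are natural. Besides Chernoff–Hoeffding bounds, we use four standard results.

- **Harris's inequality** [8]. Increasing events of independent random variables are positively correlated.
- **The Plünnecke–Ruzsa inequality** [15]. If $X,V\subset\mathbb Z$ are finite and nonempty and $|X+V|\le H|X|$, then $|kV-lV|\le H^{k+l}|X|$. Here $kV$ is the $k$-fold sumset.
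- **Ruzsa's triangle inequality** [15]. For finite sets, $|V|\,|X-Y|\le|V+X|\,|V+Y|$.
- **The Mecke formula** [12, Ch. 4]. If $\Pi$ is a Poisson process with intensity measure $\mu$ and $f\ge0$, then
$$
\mathbb E\sum_{e_1,\dots,e_r\in\Pi\text{ distinct}}f(e_1,\dots,e_r;\Pi)
=\int\mathbb E f\Big(e_1,\dots,e_r;\Pi+\sum_i\delta_{e_i}\Big)\,d\mu^r .
$$

Call a slot *open* if at most one message sends in it. In Section 7 we also allow slots to be externally *blocked*. A blocked slot is never open, and every send in it counts as a collision.

A message sends in slot $t$ exactly when $t$ is in its schedule and no earlier slot of its schedule is open. Induction on $t$ gives the following.

**Monotonicity.** *Adding messages or blocking slots can only shrink the set of open slots and postpone departures.*

Let $\pi(t)$ be the probability that slot $t$ is open. Deleting the messages born in slot $0$ shows that $\pi(t+1)\le\pi(t)$. Write $\pi(\infty)$ for the limit.

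Call an interval $I$ *self-jammed* if each slot of $I$ lies in the schedules of at least two messages born in $I$. A self-jammed interval has no open slot, since its first open slot would have two senders.

**Lemma 3.** *Suppose $S$ is almost surely infinite and $\mathbb P(0\in S)>0$. At any positive arrival rate, an interval of length $R$ is self-jammed with probability $p_R>0$, and $p_R=e^{-o(R)}$.*

*Proof.* Take $I=[0,R)$ and arrival rate $\nu$. Let $N_s$ count the messages born in $I$ whose schedules contain $s\in I$. It is Poisson with mean $\nu\,\mathbb E|S\cap[0,s]|$, which is positive and tends to infinity with $s$.

Classify the messages by the intersection of their schedule with $I$. The class sizes are independent, and each $N_s$ is increasing in them. By Harris's inequality,
$$p_R\ge\prod_{s<R}\mathbb P(N_s\ge2).$$
The factors are positive and tend to $1$. ∎

**Lemma 4.** *Almost surely $\liminf Q(T)/T\ge\nu-\pi(\infty)$.*

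*Proof.* Fix $t$. If a slot $s\ge t$ is open, it is also open in the system containing only the messages born in $[s-t,s]$. The latter events form a stationary $t$-dependent sequence, and each has probability $\pi(t)$. By the strong law, at most $(\pi(t)+o(1))T$ messages leave by time $T$, while $(\nu+o(1))T$ are born. Let $t\to\infty$. ∎

### Reductions for Theorem 1

Since $Q(T)=O(T)$ almost surely, only the lower bounds need proof.

Suppose $S$ is finite with positive probability. Then it equals some fixed finite set with positive probability. Two messages born in the same slot that both draw this set never leave. Hence $Q$ grows linearly, and we are done. So assume $S$ is almost surely infinite.

Choose $s_0$ with $\mathbb P(\min S=s_0)>0$. By monotonicity we may keep only the messages with $\min S=s_0$, and thin them further. Regarding them as born $s_0$ slots later only lowers the backlog and shifts time.

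In Sections 3–6 we therefore assume that **$S$ is infinite, $0\in S$, and the arrival rate is $2\lambda$ with $0<\lambda\le1$.** We split the messages into independent *red* and *blue* populations, each of rate $\lambda$. In these sections, self-jamming and $p_R$ refer to the blue messages alone. Put
$$
\beta=1+\log(1/p_1),\qquad a=\lambda/20 .
$$

## 3. Levels and expansion

For $t\ge1$, let $\operatorname{med}(t)$ be the largest integer $k$ with $\mathbb P(|S\cap[0,t)|\ge k)\ge\frac12$. Then $1\le\operatorname{med}(t)\le t$. This function increases in steps of $0$ or $1$ and tends to infinity. Define *levels* $j=1,2,\dots$ by
$$
t_1=1,\qquad K_j=\operatorname{med}(t_j),\qquad
t_{j+1}=\min\big(2t_j,\ \min\{t:\operatorname{med}(t)>K_j\}\big).
$$
Then $K_j\to\infty$, and
$$
t_j<t_{j+1}\le2t_j,\qquad K_j\le K_{j+1}\le K_j+1,\qquad
K_{j+1}=K_j\ \Rightarrow\ t_{j+1}=2t_j. \tag{1}
$$

Let $S_j$ consist of the first $K_j$ elements of $S\cap[0,t_j)$, or all of them if there are fewer. It is an initial segment of $S$, and $S_j\subseteq S_{j+1}$. By the choice of $K_j$,
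$$
\mathbb P(|S_j|=K_j)\ge\tfrac12,\qquad
\mathbb P\big(S_j=S\cap[0,t_j)\big)\ge\tfrac12. \tag{2}
$$

For a positive integer $M$, call level $j$ *$M$-expanding* if
$$
\mathbb E|U-S_j|\ge M|U|\qquad\text{for every }U\subset\mathbb Z\text{ with }|U|\le K_j .
$$

The next lemma shows that failure of expansion forces the sends to cluster in long intervals. Step 2 of its proof uses Ruzsa's covering argument and reproves the one-dimensional case of Schreiber's theorem on approximate subgroups (see [3]).

**Lemma 5.** *Let $J$ be an infinite set of levels, none of them $M$-expanding. There are an infinite $J'\subseteq J$ and a constant $A$ such that, for every $R$, all sufficiently large $j\in J'$ satisfy*
$$
\mathbb P\big(|S_j+[-R,R]|\le AK_j\big)\ge\tfrac34 .
$$

The point is that $A$ does not depend on $R$.

*Proof.* Put $H=4M$. For $j\in J$, negate a set witnessing non-expansion. This gives a nonempty $V_j$ with $|V_j|\le K_j$ and $\mathbb E|V_j+S_j|<M|V_j|$. By Markov's inequality, the event
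$$\mathcal E_j=\{|V_j+S_j|\le H|V_j|\}$$
has probability at least $\frac34$.

By (2), $\mathcal E_j$ intersects the event $\{|S_j|=K_j\}$. So some set $X$ of size $K_j$ has $|X+V_j|\le H|V_j|\le H|X|$. Hence
$$
K_j\le H|V_j|,\qquad |kV_j-lV_j|\le H^{k+l}K_j. \tag{3}
$$

Let $G_j=V_j-V_j$. Choose $J'$ so that the indicator functions of the $G_j$ converge pointwise along $J'$, to the indicator of a set $G$. Then $0\in G=-G$.

*Step 1: $G$ is unbounded.* Given $r$, choose $\rho$ such that $|S\cap[0,\rho]|\ge(H+1)(r+1)$ with probability more than $\frac12$. On this event, for large $j$, the set $S_j\cap[0,\rho]$ contains $H+1$ elements at mutual distances greater than $r$. This event intersects $\mathcal E_j$, and on $\mathcal E_j$ the corresponding $H+1$ translates of $V_j$ cannot be disjoint. So $G_j$ meets $(r,\rho]$ for all large $j\in J'$, and therefore so does $G$.

*Step 2: $G$ has bounded gaps.* Let $Y\subseteq G+G$ be a finite set in which no two distinct elements differ by an element of $G$. For large $j\in J'$, the same statements hold with $G_j$ in place of $G$. The sets $y+V_j$, for $y\in Y$, are then disjoint subsets of $3V_j-2V_j$. By (3), $|Y|\le H^6$.

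Take such a $Y$ of maximum size. Then $G+G\subseteq Y+G$. Let $r=\max_{y\in Y}|y|$, choose $g\in G$ with $g>r$, and put $d=g+r$. For each $x\in G$, write $x+g=y+x'$ with $y\in Y$ and $x'\in G$. Then $x<x'\le x+d$. Since $0\in G=-G$, every integer is within distance $d$ of $G$.

*Step 3: conclusion.* Fix $R$. For large $j\in J'$ we have $[-R,R]\subseteq G_j+[-d,d]$. On $\mathcal E_j$, Ruzsa's triangle inequality, the symmetry of $G_j$, and (3) give
$$
|S_j+G_j|\le\frac{|V_j+S_j|\,|2V_j-V_j|}{|V_j|}\le H^4K_j .
$$
So $A=(2d+1)H^4$ works. ∎

## 4. A lower bound on the backlog

Given $M$ and $\varepsilon>0$, define
$$
u_j=\begin{cases}e^{-\beta K_j}&\text{if level }j\text{ is }M\text{-expanding},\\ e^{-\varepsilon K_j}&\text{otherwise.}\end{cases} \tag{4}
$$

**Proposition 6.** *For any $M$ and $\varepsilon>0$, all sufficiently large $j$ satisfy*
$$
\mathbb E\,e^{-Q(T)}\le e^{-t_ju_j}\qquad\text{for every }T\ge t_j .
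$$

*Proof.* Write $K=K_j$, and partition the slots into blocks of length $R$. Call $S$ *admissible* if $S_j=S\cap[0,t_j)$ and every translate of $S_j$ meets at most $h$ blocks. We first show that if $S$ is admissible with probability at least $\frac14$, then
$$
\mathbb E\,e^{-Q(T)}\le\exp\Big(-\frac{\lambda\,t_j\,p_R^{\,h}}{16K^2R}\Big)\qquad(T\ge t_j). \tag{5}
$$

Consider pairs $\alpha=(b,F)$, where $b\in(T-t_j,T]$ and $F$ is the value of $S_j$ for some admissible $S$. Give $\alpha$ the weight
$$w_\alpha=\lambda\,\mathbb P(S\text{ is admissible and }S_j=F).$$
Let $Y_\alpha$ indicate that all blocks meeting $b+F$ are self-jammed. If $Y_\alpha=1$, every admissible red message of type $\alpha$ is still present at the end of slot $T$.

Given the blue messages, the number of these red messages is Poisson with mean $X=\sum_\alpha w_\alpha Y_\alpha$. Different blocks are self-jammed independently. Therefore
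$$
\mathbb E\,e^{-Q(T)}\le\mathbb E\,e^{-(1-1/e)X}\le\mathbb E\,e^{-X/2},
\qquad \mathbb EX\ge\lambda t_jp_R^{\,h}/4 .
$$

We now argue as in the proof of Janson's inequality [9]. The blocks meeting $b+F$ contain at most $KR$ slots. The pairs $(b',F')$ for which $b'+F'$ contains a given slot have total weight at most $\lambda K\le K$. So the pairs sharing a block with $\alpha$ have total weight at most $\Delta=K^2R$.

Delete their terms from $X$ to obtain $X_\alpha$. It is independent of $Y_\alpha$, and $X-\Delta\le X_\alpha\le X$. For $0\le s\le1/(2\Delta)$ we get
$$
\mathbb E[Y_\alpha e^{-sX}]\ge e^{-s\Delta}\,\mathbb EY_\alpha\;\mathbb Ee^{-sX_\alpha}\ge\tfrac12\,\mathbb EY_\alpha\;\mathbb Ee^{-sX}.
$$
Summing with weights $w_\alpha$ gives $-\frac{d}{ds}\log\mathbb Ee^{-sX}\ge\frac12\mathbb EX$ on this range. Hence
$$\mathbb Ee^{-X/2}\le\mathbb Ee^{-X/(2\Delta)}\le e^{-\mathbb EX/(4\Delta)},$$
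which proves (5).

By (2) we may always take $R=1$ and $h=K$. Since $\lambda p_1^K/(16K^2)\ge e^{-\beta K}$ for large $K$, this handles the expanding levels.

Suppose the proposition fails on an infinite set $J$ of non-expanding levels. Take $J'$ and $A$ from Lemma 5. By Lemma 3, choose $R$ with $p_R^{A/R}\ge e^{-\varepsilon/2}$.

Every block meeting $b+S_j$ lies inside $b+S_j+[-R,R]$. So with $h=AK_j/R$, Lemma 5 and (2) show that $S$ is admissible with probability at least $\frac14$ for large $j\in J'$. Now $p_R^{\,h}\ge e^{-\varepsilon K_j/2}$, and (5) gives the claimed bound for all large $j\in J'$. This is a contradiction. ∎

## 5. Keeping the channel jammed

We now use the red messages to define a set of *bad* slots. Forcing collisions in the bad slots will be enough to keep the channel jammed.

Divide time into consecutive *stages* $1,2,\dots$, where stage $j$ has $10K_jt_j$ slots. The *trace* of a red message born in a slot $b$ of stage $j$ is $b+S_{j+1}$. This is an initial segment of its schedule.

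Two slots are *adjacent* if they lie in a common trace. Connectivity and components of a set of slots refer to the induced subgraph. For a set $U$ of slots, let $N(U)$ be the set of red messages whose traces meet $U$.

Put $n_j=\max(1,\lfloor\lambda K_j/16\rfloor)$. A slot $t$ in stage $j$ is

- *light* if $|N(\{t\})|\le2n_j$;
- *bad* if there is a *witness* $U\subseteq[0,t]$ such that $U\cup\{t\}$ is connected, $n_j\le|U|\le2n_j$, and $|N(U)|\le2n_j$.

Both properties depend only on the red messages born by slot $t$.

**Lemma 7.** *If no bad slot in $[0,T]$ is open, and $T$ is not light, then $T$ is not open.*

*Proof.* Let $B_t$ be the set of open slots in $[0,t]$. Every component $U$ of $B_t$ satisfies the Hall-type inequality
$$|N(U)|\le|U|. \tag{6}$$
To see this, take a message in $N(U)$. Its trace contains an open slot of $U$. The first open slot of its schedule is no later than that slot, so it also lies in the trace, and hence in $U$. The message leaves there. Distinct messages leave in distinct slots, which proves (6).

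We claim that for each $t\le T$, all components of $B_t$ have size less than $n_j$, where $j$ is the stage of $t$. Suppose $t$ is the first failure. Since $n_j$ is nondecreasing, $t$ is open and its component $U^*$ has size at least $n_j$.

If $|U^*|\le2n_j$, then $U^*$ is a witness for $t$, by (6). Otherwise, consider the components of $U^*\setminus\{t\}$. Each is a component of $B_{t-1}$, has size less than $n_j$, and contains a neighbour of $t$. Take them one at a time until their union has size at least $n_j$. The union has size less than $2n_j$, so by (6) it is a witness.

In both cases $t$ is bad and open, a contradiction. This proves the claim.

Finally, if $T$ were open, then (6) applied to its component would make $T$ light. ∎

**Proposition 8.** *For every $\gamma>0$ there is an $M$ such that, for all sufficiently large $j$ and every slot $t$ in stage $j$:*

1. *$\mathbb P(t\text{ is light})\le e^{-aK_j}$ and $\mathbb P(t\text{ is bad})\le e^{-aK_j}$;*
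2. *if level $j$ is $M$-expanding, then $\mathbb P(t\text{ is bad})\le e^{-\gamma K_j}$.*

A direct union bound over connected witnesses is too expensive. Instead we place each witness in a small container, in the spirit of Sapozhenko's method [13]. The use of expansion to keep clusters small is familiar from expander codes [14].

*Proof.* Write $K=K_j$ and $n=n_j$. For large $j$ we have $\lambda K/32\le n\le\lambda K/16$. Call a set $U$ *sparse* if $|N(U)|\le2n$. Subsets of sparse sets are sparse.

We consider only red messages born by slot $t$. By (1), their traces have at most $2K$ elements and diameter less than $2t_j$. The expected number of these traces containing a given slot is at most $\lambda\,\mathbb E|S_{j+1}|\le2K$.

*Step 1: a fixed set.* By connectivity, every witness lies in $W=[t-2Kt_j,\,t]$. By (1),
$$(2K+1)t_j\le10K_{j-1}t_{j-1}.$$
So if $b+S_j$ meets $W$, then $b$ lies in stage $j-1$ or $j$. The trace of a message born at such a $b$ contains $b+S_j$.

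Hence, for a fixed nonempty $U\subseteq W$, the variable $|N(U)|$ is Poisson with some mean
$$\sigma\ge\lambda\,\mathbb E|U-S_j|\ge\lambda K/2\ge8n.$$
The probability that it is at most $2n$ is at most $2^{2n}e^{-\sigma/2}\le e^{-\sigma/4}$. Thus
$$
\mathbb P(U\text{ is sparse})\le\exp\big(-\tfrac\lambda4\,\mathbb E|U-S_j|\big). \tag{7}
$$
Taking $U=\{t\}$ proves the bound for light slots.

*Step 2: popular differences.* Fix an integer $m\ge1$. Constants in $O(1)$ below depend only on $m$. Let
$$
D=\big\{d\in\mathbb Z:\ \mathbb E|S_j\cap(S_j+d)|\ge K/(2m)\big\}.
$$
Then $0\in D=-D$. The expectations in this definition sum to $\mathbb E|S_j|^2\le K^2$, so $|D|\le2mK$.

Call a set $P$ *separated* if no two distinct elements differ by an element of $D$. If $P$ is separated and $|P|=m$, Bonferroni's inequality gives
$$
\mathbb E|P-S_j|\ge\frac{mK}2-\binom m2\frac K{2m}\ge\frac{mK}4. \tag{8}
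$$

*Step 3: chains and candidates.* Given red messages $e_1,\dots,e_r$, let $Z_i$ be the union of $\{t\}$ and the traces of $e_1,\dots,e_i$. A *chain* is a sequence of $r\le m$ distinct messages in which the trace of each $e_i$ meets $Z_{i-1}+D$. The empty sequence is a chain. A chain has two types of *candidates*:

- Type I: separated subsets of $Z_r\cap W$ of size $m$.
- Type II: sets $U\subseteq W$ with $n\le|U|\le2n$ such that $U\subseteq P+D$ for some $P\subseteq Z_r$ with $|P|<m$.

Since $|Z_r|\le1+2mK$, a chain has at most $K^{O(1)}$ candidates of type I and at most $K^{O(1)}2^{2m^2K}$ of type II. When $m=1$ there are none of type II.

We claim that if $t$ is bad, then some chain has a sparse candidate. Let $U$ be a witness. Start with the empty chain and $P=\varnothing$. We keep $P$ separated and contained in $U\cap Z_r$. While $|P|<m$ and $U\not\subseteq P+D$, do the following.

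- If $t\in U\setminus(P+D)$, add $t$ to $P$.
- Otherwise, since $U\cup\{t\}$ is connected, some trace contains both a slot $x\in U\setminus(P+D)$ and a slot of $\{t\}\cup(P+D)\subseteq Z_r+D$. Add $x$ to $P$. Append the message with this trace to the chain, unless it is already there.

The procedure stops after at most $m$ steps. At that point either $P$ is a sparse candidate of type I, or $U$ is a sparse candidate of type II. This proves the claim.

*Step 4: the union bound.* Given $e_1,\dots,e_{i-1}$, the intensity measure of the possible choices for $e_i$ is at most $2K|Z_{i-1}+D|\le K^{O(1)}$. So the product intensity measure of all chains is at most $K^{O(1)}$.

Apply the Mecke formula to the number of pairs consisting of a chain and one of its sparse candidates. For a fixed chain, the candidates are fixed sets. Inserting the chain's messages into the process can only enlarge each $N(U)$, so (7) still applies to every candidate.

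Taking $m=1$ and using (7) and (8), we obtain
$$\mathbb P(t\text{ is bad})\le K^{O(1)}e^{-\lambda K/16}\le e^{-aK}$$
for large $j$. This proves part 1.

If level $j$ is $M$-expanding, each type II candidate has $|U|\le K$, and so $\mathbb E|U-S_j|\ge Mn\ge\lambda MK/32$. Hence, for any $m$,
$$
\mathbb P(t\text{ is bad})\le K^{O(1)}\Big(e^{-\lambda mK/16}+2^{2m^2K}e^{-\lambda^2MK/128}\Big).
$$
Choose $m$ with $\lambda m/16\ge\gamma+1$, and then $M$ with $\lambda^2M/128\ge2m^2+\gamma+1$. This proves part 2. ∎

## 6. Proof of Theorem 1

Fix $C\ge4$ and $\theta\in(0,\frac12]$. It suffices to prove that almost surely
$$
Q(T)\ge\tfrac C2\log T\ \text{ for all large }T,
\qquad
Q(T)\ge\tfrac12T^{1-\theta}\ \text{ for infinitely many }T. \tag{9}
$$
The theorem then follows by letting $C\to\infty$ and $\theta\to0$ along a sequence.

Set
$$\kappa=3/\theta,\qquad\varepsilon=a/(2\kappa),\qquad\gamma=\kappa\beta+a.$$
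Take $M$ from Proposition 8, define $u_j$ by (4), and put $x_j=t_ju_j$. Note that $e^{-\beta K_j}\le u_j\le1$.

With these choices, whether or not level $j$ is expanding, a slot in a sufficiently late stage $j$ is bad with probability at most $e^{-aK_j/2}u_j^\kappa$. So the expected number $b_j$ of bad slots in stage $j$ satisfies
$$
b_j=O\big(K_je^{-aK_j/2}\,t_ju_j^\kappa\big). \tag{10}
$$
Implied constants in this section do not depend on $j$ or $T$.

### Case 1: for every large $T$, some level has $t_j\le T$ and $x_j>\max(C\log T,\ t_j^{1-\theta})$

These levels tend to infinity with $T$. By Proposition 6 and Markov's inequality,
$$\mathbb P(Q(T)\le x_j/2)\le e^{-x_j/2}\le T^{-2}.$$
Likewise, for the infinitely many large $j$ with $x_j>t_j^{1-\theta}$,
$$\mathbb P\big(Q(t_j)\le t_j^{1-\theta}/2\big)\le\exp(-t_j^{1-\theta}/2).$$
Both bounds are summable, so the Borel–Cantelli lemma gives (9).

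### Case 2: for infinitely many $T$, every level with $t_j\le T$ has $x_j\le\max(C\log T,\ t_j^{1-\theta})$

Let $T\to\infty$ through these values. We will show that $\pi(T)\to0$. By Lemma 4 the backlog then grows linearly, which gives (9). Put $y=C\log T$ and $L=\lfloor\sqrt T\rfloor$.

Call level $j$ *ordinary* if $u_j\le t_j^{-\theta}$, and *exceptional* otherwise. For an ordinary level, (10) gives $b_j=O(t_j^{-2})$. An exceptional level with $t_j\le T$ satisfies
$$t_j^{1/2}\le t_j^{1-\theta}<x_j\le y. \tag{11}$$
Also, by (1) and the bounds $j,K_j\le t_j$, any slot $s$ in a stage $j\ge2$ satisfies
$$t_j\le s\le10t_j^3. \tag{12}$$

**Claim A.** *The expected number of bad slots in $[0,T]$ is $o(\log T)$.*

By (12), only levels with $t_j\le T$ matter. The ordinary ones contribute $O(1)$. By (10), (11) and $u_j^\kappa\le u_j$, the exceptional ones contribute at most a constant times
$$
\sum_{K\ge1}Ke^{-aK/2}\,\Sigma_K(y),
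\qquad\text{where}\quad
\Sigma_K(y)=\sum_{j:\ K_j=K,\ x_j\le y}x_j. \tag{13}
$$

By (1), the values $t_j$ with $K_j=K$ double successively. Those with $t_j\le y$ contribute at most $2y$ to $\Sigma_K(y)$. The others have $y<t_j\le ye^{\beta K}$, so there are at most $2\beta K+1$ of them. Hence $\Sigma_K(y)/y\le2\beta K+3$.

For fixed $K$, only finitely many levels have $K_j=K$, so $\Sigma_K(y)/y\to0$. By dominated convergence, (13) is $o(y)$. This proves Claim A.

**Claim B.** *There is a constant $c>0$ such that $[L,T]$ contains a bad slot with probability $O(T^{-c})$, and each slot of $[L,T]$ is light with probability $O(T^{-c})$.*

For large $T$, (12) shows that every stage meeting $[L,T]$ has $T^{1/7}\le t_j\le T$. By (11), its level is ordinary. So the expected number of bad slots in $[L,T]$ is
$$O\Big(\sum_{j:\ t_j\ge T^{1/7}}t_j^{-2}\Big)=O(T^{-1/7}).$$
A slot in such a stage is light with probability at most
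$$e^{-aK_j}\le u_j^{a/\beta}\le T^{-\theta a/(7\beta)}.$$
This proves Claim B.

We now make $L$ attempts to start a jam. For $0\le i<L$, *attempt $i$* is the construction of Section 5 with the time origin moved to $iL$. It uses only the messages born in slot $iL$ or later.

The attempt *ignites* if at least two blue messages are born in each of its bad slots in $[iL,(i+1)L)$. Since $0\in S$, those slots are then not open. Ignition depends only on the messages born in that interval, so the attempts ignite independently, with a common probability $g$. Let $Z$ be the number of bad slots in $[0,L)$. By Jensen's inequality and Claim A,
$$g=\mathbb E\,p_1^{\,Z}\ge p_1^{\,\mathbb EZ}=T^{-o(1)}.$$

The attempt *fails* if it has a bad slot in $[(i+1)L,T]$, or if $T$ is light for it. Since $T-iL\in[L,T]$, Claim B bounds the probability of failure by $O(T^{-c})$. Failure of attempt $i$ is independent of whether the earlier attempts ignite.

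If some attempt ignites and does not fail, then $T$ is not open, by Lemma 7 and monotonicity. Considering the first attempt that ignites, we get
$$
\pi(T)\le(1-g)^L+\sum_{i<L}(1-g)^i\,O(T^{-c})\le e^{-gL}+O(T^{-c}/g)\longrightarrow0 .
$$
This completes Case 2 and the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

This section uses only monotonicity and Lemmas 3 and 4. Fix a backoff protocol and an arrival rate $\nu$. The hypotheses of Lemma 3 hold, and $p_R$ now refers to all messages.

Suppose each slot is blocked independently with probability $z$. Let $\phi(z)$ be the resulting value of $\pi(\infty)$. By Lemma 4 it suffices to prove $\phi(0)=0$. We remove the blocking a little at a time, replacing it by noise from a reservoir of waiting messages. Reservoirs also play a central role in [6]. Put
$$c=\tfrac12\,\mathbb P\big(\mathrm{Poisson}(\nu/100)\ge2\big)>0.$$

**Lemma 9.** *Let $0<\delta\le\min(1,\nu/100)$, and let $z,z'\in[0,1]$ satisfy $(1-z')(1-c)\le1-z$. If $\phi(z)<\delta$, then $\phi(z')<\delta$.*

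Clearly $\phi(1-\delta/2)<\delta$. Each application of the lemma multiplies $1-z$ by $1/(1-c)$, until it reaches $1$. So finitely many applications give $\phi(0)<\delta$. As $\delta$ is arbitrarily small, Theorem 2 follows.

*Proof of Lemma 9.* Fix $\delta'$ with $\phi(z)<\delta'<\delta$. We study the system with blocking probability $z'$.

*Alarms.* There are arbitrarily small $q>0$ for which some $k\in\mathbb Z_{\ge0}\cup\{\infty\}$ has the following properties: $q_i\ge q$ for all $i\le k$, and $q_k=q$ if $k$ is finite. If $\inf_iq_i>0$, take $k=\infty$. Otherwise take $q=q_k$ to be a record minimum of the sequence.

Put $L=\lfloor1/q\rfloor$. We take $q$ small, so that in particular $(1-q)^L\ge\frac13$. Constants in $\Omega(L)$ do not depend on $q$ or $k$.

Call a message *young* if it has had at most $k$ collisions. Give every message an alarm that rings independently with probability $q$ in each slot from its birth onwards. A young message with $i$ collisions sends if its alarm rings, and otherwise sends with probability $(q_i-q)/(1-q)$. This realises the given protocol. A young message cannot cease to be young without its alarm ringing.

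Divide time into windows of length $L$. Call a window *primed* if at least $\nu L/8$ young messages are present at its start. These messages form its *reservoir*.

*Primed windows persist.* Condition on any history that makes a window primed. In each slot of the window, select $h=\lfloor\nu L/100\rfloor$ reservoir messages that are still present and young, by a rule depending only on the past. If there are too few, make up the number with independent dummy alarms. *Mark* the slot if at least two of the $h$ alarms ring.

The selected alarms are independent of the past, of the blocking, and of the births and coins of all messages born in the window. So the marks are independent and identically distributed, and are independent of the blocking and of those new messages. For small $q$, a slot is marked with probability at least $c$.

Define a *comparison system* containing only the messages born in the window, in which both the blocked and the marked slots are blocked. Its blocking probability is at least $1-(1-z')(1-c)\ge z$. With probability $1-e^{-\Omega(L)}$, all of the following hold.

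1. The comparison system has at most $\delta'L$ open slots in the window.
2. At least $\nu L/32$ reservoir messages have no alarm in the window.
3. At least $\nu L/4$ messages born in the window have no alarm in the window.

Items 2 and 3 are Chernoff bounds, since the means are at least $\nu L/24$ and $\nu L/3$.

For item 1, choose a constant $\ell$ such that, with blocking probability $z$ and an empty start, the expected fraction of open slots among the first $\ell$ is less than $\delta'$. Cut the window into pieces of length $\ell$, and restart the comparison system from empty in each piece. By monotonicity this only adds open slots. The pieces are now independent, so Hoeffding's inequality applies.

Suppose items 1–3 hold. We show by induction that no dummy is used. As long as none has been used, every marked slot is a collision in the real system. The real open slots so far are therefore open in the comparison system, and at most $\delta'L$ messages have left during the window. So at least $\nu L/32-\delta'L\ge h$ reservoir messages are available for the next slot.

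Thus the real window has at most $\delta'L$ open slots. It ends with at least $\nu L/4-\delta'L\ge\nu L/8$ young messages, so the next window is primed. Let $\eta=e^{-\Omega(L)}$ bound the probability that one of items 1–3 fails.

*Primed windows arise.* If a window is self-jammed and item 3 holds, then the next window is primed. By Lemma 3, for large $L$ and any history, this has probability at least $p_L-e^{-\Omega(L)}\ge p_L/2$.

Let $f_i$ be the probability that window $i$ is not primed. We have shown that
$$f_{i+1}\le(1-p_L/2)f_i+\eta,$$
so $\limsup f_i\le2\eta/p_L$. Averaging the probability of being open over a late window gives
$$\phi(z')\le\delta'+\eta+2\eta/p_L .$$
Since $\eta=e^{-\Omega(L)}$ and $p_L=e^{-o(L)}$, the right side is less than $\delta$ when $q$ is small enough. ∎

**Remark.** The absence of a global clock is essential. With a global clock, acknowledgements suffice to sustain every Poisson arrival rate below $1/e$ [7].
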